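\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Lo}{\operatorname{Lo}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}

\begin{document}
\title{Quasiperiodic locally convex curves and the \\
symplectic leaves of the Gelfand--Dickey bracket}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a smooth curve $\gamma:\RR\to\RR^N$ locally convex if its Wronskian has no zeros, and say that it has monodromy $M$ if $\gamma(t+1)=M\gamma(t)$. Khesin and Ovsienko reduced the classification of the symplectic leaves of the second Gelfand--Dickey bracket to the homotopy classification of such curves. The cases $N\le3$ and $M=\pm I$ were treated by the 1990s. We solve the problem for all $N$ and $M$. For $N\ge3$ there is one leaf for each conjugacy class in the universal cover of $GL_N^+(\RR)$. Each Jordan form has at most one further leaf, which exists precisely when the sizes of the Jordan blocks satisfy a parity condition. These further leaves are described by a factorization theorem.
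\end{abstract}

\section{Introduction}

For a smooth curve $\gamma:\RR\to\RR^N$ write $\Phi_\gamma=(\gamma,\gamma',\ldots,\gamma^{(N-1)})$. We call $\gamma$ {\sl locally convex} if its Wronskian $\det\Phi_\gamma$ has no zeros. This is a property of the radial projection of $\gamma$ to $\Ss^{N-1}$; for $N=3$ it says that the geodesic curvature does not vanish. Given $M\in GL_N^+(\RR)$, let $\cQ(M)$ be the space of locally convex curves with $\gamma(t+1)=M\gamma(t)$, in the $C^\infty$ topology. The path $\Phi_\gamma(t)\Phi_\gamma(0)^{-1}$, $0\le t\le1$, lifts the {\sl monodromy} $M$ to the universal cover $\tilde G$ of $GL_N^+(\RR)$. For $N\ge3$ there are two possible lifts. Little \cite{Little} discovered that, for $N=3$, the closed curves of positive Wronskian nevertheless fall into three components.

The coordinates of $\gamma\in\cQ(M)$ are a basis of solutions of a unique operator
\[ L=\partial^N+a_1\partial^{N-1}+\cdots+a_N \]
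with smooth real $1$-periodic coefficients, and all such operators arise in this way. A {\sl leaf} is a path component of the set of operators with monodromy in a given conjugacy class. A path in the class of $M$ has the form $h_sMh_s^{-1}$, so the leaves over this class correspond to the orbits of the centralizer $Z(M)\subset GL_N(\RR)$ on the set of components of $\cQ(M)$. Khesin and Ovsienko \cite{KO} proved that these sets are the symplectic leaves of the second Gelfand--Dickey bracket; see also \cite{EK}. For the bracket on operators with $a_1=0$, the classical $W_N$-algebra, one keeps the leaves with $\det M=1$ and rescales the curves to have constant Wronskian.

For $N=2$ the list of leaves is the classification of Hill operators, or of coadjoint orbits of the Virasoro algebra \cite{Kuiper,LP,Segal}. Khesin and B.~Shapiro \cite{KS1,KS2} treated $N=3$ and brought out the role of disconjugate curves and of the Jordan form of $M$. Scalar monodromy is covered by the work of B.~Shapiro, M.~Shapiro and Anisov \cite{SS,ShapiroM,Anisov}. Later work has concentrated on arcs with prescribed end frames, whose topology is now known in considerable detail \cite{S2,S3,GS2,AGS}. As far as we know, the leaves have not been classified for any $N\ge4$. We do this here.

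A curve is {\sl convex} on an interval $J$, and its operator is {\sl disconjugate} on $J$, if no nonzero solution has $N$ zeros in $J$, counted with multiplicity. A component of $\cQ(M)$ is {\sl tight} if all its curves are convex on $(0,1)$, and {\sl loose} otherwise; we borrow these two words from \cite{S3,GS2}. We apply them also to the curves in the component, to their operators and to their leaf. Since time can be translated, a tight curve is convex on every open interval of length $1$.

For an eigenvalue $\mu$ of $M$, let $\lambda_1(\mu)\ge\lambda_2(\mu)\ge\cdots$ be the sizes of its Jordan blocks, followed by zeros. Call $M$ {\sl admissible} if
\[
\begin{array}{ll}
\lambda_2(\mu)\equiv\lambda_3(\mu),\quad \lambda_4(\mu)\equiv\lambda_5(\mu),\ \ldots \pmod 2 & \text{for all }\mu>0,\\[2pt]
\lambda_1(\mu)\equiv\lambda_2(\mu),\quad \lambda_3(\mu)\equiv\lambda_4(\mu),\ \ldots \pmod 2 & \text{for all }\mu<0.
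\end{array}
\]
Nothing is required of nonreal eigenvalues.

\begin{theo}\label{theo:curves}
Let $N\ge3$ and $M\in GL_N^+(\RR)$.
\begin{enumerate}[(a)]
\item The space $\cQ(M)$ has exactly four loose components, distinguished by the sign of the Wronskian and the lift of $M$ to $\tilde G$.
\item It has a tight component if and only if $M$ is admissible. In this case $Z(M)$ permutes the tight components transitively.
\end{enumerate}
\end{theo}

\begin{theo}\label{theo:leaves}
For $N\ge3$, the second Gelfand--Dickey bracket has exactly one loose leaf for each conjugacy class of $\tilde G$, exactly one tight leaf for each admissible conjugacy class of $GL_N(\RR)$, and no other leaves.
\end{theo}

For example, $I$ is admissible exactly when $N$ is odd, which accounts for Little's third component. A matrix with simple spectrum is admissible exactly when it has no negative eigenvalue. In $GL_3^+(\RR)$ the inadmissible Jordan forms are $\diag(-a,-b,c)$, $\diag(a,a,b)$, and the one with blocks of sizes $2$ and $1$ for the eigenvalue $a$, where $a,b,c>0$ and $a\ne b$. When comparing counts, note that a leaf may come from several components of $\cQ(M)$.

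Tightness can be recognized without deforming the operator. Call an operator {\sl elementary} in either of two cases:
\begin{itemize}
\item its monodromy is scalar, and it is disconjugate on $(0,1)$;
\item the invariant factors of its monodromy all equal one quadratic polynomial without simple real roots, and it is disconjugate on some closed interval of length $1$.
\end{itemize}
Let $\log_1\mu,\log_2\mu,\ldots$ be the logarithms of $\mu$, ordered by the absolute value of the imaginary part.

\begin{theo}\label{theo:factor}
An operator is tight if and only if it is a product of elementary operators. If the congruences defining admissibility are equalities for $M$, then the tight leaf with monodromy $M$ contains the operator with constant coefficients
\[ \prod_\mu\prod_j(\partial-\log_j\mu)^{\lambda_j(\mu)}. \]
\end{theo}

Section 2 collects the known facts about arcs that we need, and Section 3 deals with loose curves. Section 4 contains the main step: convexity over one period, when imposed on a whole component, forces inequalities among points of a curve which are many periods apart. In Section 5 we deduce from them the parity condition and most of the uniqueness statement. Tight operators are constructed in Section 6, and the proofs are completed in Section 7. Section 8 compares the answer with the unitary dual of $GL_N(\RR)$.

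\section{Previous results}

A {\sl flag} $x$ is a basis $(u_1,\ldots,u_N)$ of $\RR^N$, taken up to right multiplication by upper triangular matrices with positive diagonal. We write $x_j$ for the span of $u_1,\ldots,u_j$. The group $GL_N(\RR)$ acts on the space of flags, which the Gram--Schmidt process identifies with $O(N)$. Flags $x$ and $y$ are {\sl transversal} if $x_j\cap y_{N-j}=0$ for all $j$. By the Bruhat decomposition, a path of pairs of flags along which all the numbers $\dim(x_i\cap y_j)$ are constant is obtained from its initial pair by a path in $GL_N(\RR)$ starting at $I$.

The {\sl Frenet frame} $\fF_\gamma(t)$ is the flag of $\Phi_\gamma(t)$. A smooth curve $\Gamma$ in $O(N)$ is a Frenet frame if and only if $\Gamma^{-1}\Gamma'$ is tridiagonal with positive subdiagonal entries $\kappa_1,\ldots,\kappa_{N-1}$. An {\sl arc} is a continuous curve of flags on a compact interval, made of finitely many Frenet frames. Convergence of arcs means smooth convergence on each piece of a fixed subdivision. An arc is {\sl convex} on $J$ if its values at distinct points of $J$ are transversal.

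The group $\Lo$ of unipotent lower triangular matrices is an open set of flags. It is a component of the set of flags transversal to $(e_N,\ldots,e_1)$. Put $\ell_i(t)=I+tE_{i+1,i}$, and let $\Pos$ be the set of products $\ell_{i_1}(t_1)\cdots\ell_{i_r}(t_r)$ with all $t_j>0$, where $i_1\cdots i_r$ is a reduced word for the longest permutation.

\begin{prop}\label{prop:known}
The following statements hold.
\begin{enumerate}[(a)]
\item {\rm(\cite{Coppel})} A curve $\gamma$ is convex on $J$ if and only if $\fF_\gamma$ is. For compact $J$, this holds if and only if some flag is transversal to $\fF_\gamma(t)$ for all $t\in J$.
\item {\rm(\cite{GS0}, \cite[Theorem 1]{GS1})} An arc fails to be transversal to a given flag only at isolated times. If $\Gamma_m\to\Gamma$, $y^m\to y$, and $\Gamma_m(t)$ is transversal to $y^m$ for all $t$ in an open interval $J$, then $\Gamma(t)$ is transversal to $y$ for all $t\in J$.
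\item {\rm(\cite{Lusztig,GS0})} The set $\Pos$ is open in $\Lo$ and does not depend on the reduced word. It is stable under multiplication on either side by $\ell_i(t)$, $t\ge0$, and its parametrization above is a diffeomorphism. There is a smooth arc in $\Lo$ from $u$ to $u'$ if and only if $u^{-1}u'\in\Pos$.
\item {\rm(\cite{Anisov,ShapiroM,GS1})} Convexity on $(0,1)$ is preserved along paths of arcs on $[0,1]$ with fixed ends. Two smooth arcs which are convex on $(0,1)$ and have the same ends are joined by a path of such arcs.
\item {\rm(\cite{Little,ShapiroM,GS2})} Let $N\ge3$. In each homotopy class of paths between two flags, the smooth arcs which are not convex on $(0,1)$ form a nonempty path connected set.
\end{enumerate}
\end{prop}

Item (d) is usually stated in the spin group. This makes no difference: lifts of convex arcs with a common origin stay in one open Bruhat cell, and the open cell from which an arc arrives at a point is determined by that point \cite{GS0}.

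By (a), convexity of smooth arcs on a compact interval is an open condition, even for uniform convergence. By (b), convexity on an open interval is a closed condition. Also by (b), the ends of an arc which is convex on $(0,1)$ are transversal to its interior values, so the arc is convex on $[0,1]$ as soon as its ends are transversal. In particular,
\begin{equation}\label{eq:persist}
\begin{gathered}
\text{convexity on $[0,1]$ is preserved along paths}\\
\text{of smooth arcs with transversal ends.}
\end{gathered}
\end{equation}
By (a) and (c), the pairs of ends of smooth arcs convex on $[0,1]$ form a single orbit of $GL_N(\RR)$.

We use two simple perturbations. Let $\theta$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For matrices $a,b$ close to $I$, the curve
\begin{equation}\label{eq:ends}
\bigl((1-\theta(t))a+\theta(t)b\bigr)\gamma(t),\qquad 0\le t\le1,
\end{equation}
is close to $\gamma$ and its frame goes from $a\fF_\gamma(0)$ to $b\fF_\gamma(1)$. Next, fix a smooth $\chi\ge0$ of compact support with $\sum_j\chi(t-j)=1$, and put
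\[ (\Pi_M\beta)(t)=\sum_{j\in\ZZ}\chi(t-j)M^j\beta(t-j). \]
This is a projection onto the curves with monodromy $M$. If $\gamma\in\cQ(M)$ and $M'$ is close to $M$, then $\Pi_{M'}\gamma\in\cQ(M')$ is close to $\gamma$ on compact sets. If $\Gamma$ is a Frenet frame with $\Gamma(t+1)=M\Gamma(t)$, then $\Pi_M(\Gamma e_1)\in\cQ(M)$ has frame $\Gamma$. Two curves in $\cQ(M)$ with the same frame differ by a positive periodic factor, and so lie in the same component.

\section{Corners and loose curves}

Let $\Sigma\subset\RR$ be a finite union of cosets of $\ZZ$. A {\sl broken curve} is a continuous curve of flags with $\Gamma(t+1)=M\Gamma(t)$ which is a smooth arc between consecutive points of $\Sigma$. For instance, a smooth arc on $[0,1]$ from $x$ to $Mx$ extends to a broken curve with $\Sigma=\ZZ$.

\begin{lemma}\label{lemma:round}
Each broken curve $\Gamma$ determines a component $[\Gamma]$ of $\cQ(M)$. It is constant along paths of broken curves, and $\gamma\in[\fF_\gamma]$ for $\gamma\in\cQ(M)$. There are curves in $[\Gamma]$ whose frames converge to $\Gamma$, uniformly on compact sets and smoothly away from $\Sigma$.
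\end{lemma}

\pf
Choose $\delta>0$ so that the intervals $[t_0-\delta,t_0+2\delta]$, $t_0\in\Sigma$, are disjoint. Let $\rho:\RR\to[0,1]$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. For $t_0\in\Sigma\cap[0,1)$ and $0<\epsilon<\delta$ put $\rho_\epsilon(t)=\rho((t-t_0)/\epsilon)$. Replace each $\kappa_j$ by $(1-\rho_\epsilon)\kappa_j+\rho_\epsilon$ and integrate from $\Gamma(t_0-\delta)$. The result is smooth at $t_0$ and equals $a\Gamma$ after $t_0+\epsilon$, where $a=I+O(\epsilon)$. On $[t_0+\delta,t_0+2\delta]$ return from $a\Gamma$ to $\Gamma$ as in \eqref{eq:ends}. Transport these changes by the powers of $M$.

For small $\epsilon$ we obtain the frame of a curve in $\cQ(M)$, which depends continuously on $\epsilon$ and $\Gamma$ and converges as stated when $\epsilon\to0$. Let $[\Gamma]$ be its component. If $\Gamma$ is smooth, using $s\rho$ for $0\le s\le1$ joins the new frame to $\Gamma$.
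\qed

\begin{lemma}\label{lemma:loose}
Let $N\ge3$. For each sign of the Wronskian and each lift $\tilde M$ of $M$ there is exactly one loose component of $\cQ(M)$.
\end{lemma}

\pf
Let $x$ be a flag of the given orientation. The lift $\tilde M$ specifies a homotopy class of paths from $x$ to $Mx$. Choose in it a smooth arc $\Gamma$ which is not convex on $(0,1)$. By Proposition \ref{prop:known}(e) this is possible, and $\cC_x=[\Gamma]$ depends only on $x$. By the last statement of Lemma \ref{lemma:round}, $\cC_x$ is loose and has the prescribed invariants.

Perturbing the ends by \eqref{eq:ends} shows that $\cC_x$ is locally constant in $x$, and hence constant. Any loose component with these invariants contains a curve $\gamma$ which is not convex on $(0,1)$, and so equals $\cC_x$ for $x=\fF_\gamma(0)$.
\qed

\section{Strings and nested sets}

In this section $\cC$ is a tight component of $\cQ(M)$. After a change of basis we assume that its curves have positive Wronskian. For $T=\{t_1<\cdots<t_N\}\subset\RR$ put
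\[ D_\gamma(T)=\det(\gamma(t_1),\ldots,\gamma(t_N)). \]
Call $T$ {\sl good} if $D_\gamma(T)\ge0$ for all $\gamma\in\cC$.

Sets of diameter less than $1$ are good: on them $D_\gamma$ has no zeros, and it is positive when the points are close together. The image of a good set under an increasing diffeomorphism which commutes with $t\mapsto t+1$ is good, since such reparametrizations preserve $\cC$. A third way to obtain good sets comes from replacing a piece of the curve by a chord.

\begin{lemma}\label{lemma:exchange}
Let $T$ be good and let $\alpha<\beta<\alpha+1$ be such that $T+\ZZ$ does not meet $(\alpha,\beta)$. Put
\[ A=\{j\in\ZZ\mid\alpha+j\in T\},\qquad B=\{j\in\ZZ\mid\beta+j\in T\}. \]
The two sets obtained from $T$ by changing $(A,B)$ to $(A\cap B,A\cup B)$ and to $(A\cup B,A\cap B)$ are good.
\end{lemma}

\pf
We may assume $N\ge2$. Fix $\gamma\in\cC$ and $c>0$, and write $\Gamma=\fF_\gamma$. For small $\epsilon$ the interval $J=[\alpha-\epsilon,\beta+\epsilon]$ has length less than $1$ and meets $T+\ZZ$ at most in $\alpha$ and $\beta$. By Proposition \ref{prop:known}(a) we can choose coordinates with $\Gamma(J)\subset\Lo$ and $\Gamma(\alpha)=I$.

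The longest permutation has a reduced word in which the letter $1$ occurs once. Hence $\Gamma(\beta)=u\,\ell_1(a)\,u'$, where $a>0$ and $u,u'$ are products of matrices $\ell_i(t)$ with $i\ge2$ and $t>0$. These fix $e_1$. As $a'$ runs from $0$ to $a$, the first vector $e_1+a'ue_2$ of the flag $y=u\,\ell_1(a')$ moves along a segment from the ray of $\gamma(\alpha)$ to the ray of $\gamma(\beta)$. Choose $a'$ so that it lies on the ray of $\gamma(\alpha)+c\gamma(\beta)$.

Both $\Gamma(\alpha-\epsilon)^{-1}y$ and $y^{-1}\Gamma(\beta+\epsilon)$ belong to $\Pos$. So there is an arc $J\to\Lo$ with the same ends as $\Gamma|_J$ and one corner, at which its value is $y$. Round this corner as in Lemma \ref{lemma:round}. The resulting smooth arc lies in $\Lo$, so it is convex and can be deformed to $\Gamma|_J$ with fixed ends. Inserting it in every period gives a broken curve $\hat\Gamma$ with $[\hat\Gamma]=\cC$.

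Move $\alpha$ to the time of the corner and $\beta$ to $\beta+\epsilon$. This turns $T$ into another good set, and by Lemma \ref{lemma:round} the corresponding inequality holds for $\hat\Gamma e_1$. Let the size of the rounding tend to $0$, and then let $\epsilon\to0$. We find that $D_\gamma(T)$ remains nonnegative when each column $\gamma(\alpha+j)$, $j\in A$, is replaced by
\[ \gamma(\alpha+j)+c\gamma(\beta+j). \]
For $j\in A\cap B$ this replacement has no effect. The new determinant is therefore a polynomial in $c$ of degree at most $|A\smallsetminus B|$, and it is nonnegative for all $c>0$. Its coefficient of degree $|A\smallsetminus B|$ is thus nonnegative. This coefficient is $D_\gamma(T')$, where $T'$ is the first set in the statement.

For the second set, move $\alpha$ to $\alpha-\epsilon$ and $\beta$ to the time of the corner, and argue in the same way.
\qed

A {\sl string} of length $d$ is a set $\{t,t+1,\ldots,t+d-1\}$, and its {\sl shadow} is the open interval $(t-1,t+d)$. Suppose that $T$ is a union of strings in distinct classes modulo $\ZZ$. We call $T$ {\sl nested} if each of these strings lies in the shadow of every other one of equal or greater length.

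\begin{prop}\label{prop:nested}
Every nested set of $N$ points is good.
\end{prop}

\pf
First fix the lengths of the strings. The conditions on shadows define a convex open set of starting points. Two nested sets are therefore joined by a path in this set along which, at finitely many moments, exactly two strings pass through the same class modulo $\ZZ$. Between these moments the set changes by reparametrization. At such a moment one of the two strings contains the other, because of the condition on shadows, and Lemma \ref{lemma:exchange} interchanges them. Thus it suffices to find one good nested set for each list of lengths.

We use descending induction on the number of strings. If there are $N$ strings, the diameter is less than $1$. Otherwise let $d$ be the smallest length greater than $1$, and replace one occurrence of $d$ in the list by $d-1$ and $1$. Let this string of length $d-1$ start at $0$. Let the strings of length at least $d$ start at distinct points of $(0,\frac12)$. Place the remaining strings, which are single points, at distinct points of $(d-\frac32,d-1)$.

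This set is nested, and hence good by induction. Let $\alpha+d-1$ be the last of the single points and apply Lemma \ref{lemma:exchange} with $\beta=0$. Here $A=\{d-1\}$ and $B=\{0,\ldots,d-2\}$, so that point moves to $d-1$. We obtain a good nested set with the original lengths.
\qed

We also need the confluent form of these inequalities. Let $m=(m_0,\ldots,m_l)$ be a sequence of positive integers with sum $N$. For a flag $x$ with basis $(u_i)$ define $\Delta_m(x)$ by
\[ \bigwedge_{j=0}^{l}\bigl(M^ju_1\wedge\cdots\wedge M^ju_{m_j}\bigr)=\Delta_m(x)\,u_1\wedge\cdots\wedge u_N. \]
The sign of $\Delta_m(x)$ depends only on the flag and is invariant under $Z(M)$. Put $\cU(\cC)=\{\fF_\gamma(0)\mid\gamma\in\cC\}$. This set is open, since a curve can be perturbed freely near $t=0$.

\begin{lemma}\label{lemma:unimodal}
If $m$ is unimodal then $\Delta_m\ge0$ on $\cU(\cC)$.
\end{lemma}

\pf
The sets $\{j\mid m_j\ge i\}$ are intervals of integers and decrease with $i$. So $T_\epsilon=\{j+i\epsilon\mid1\le i\le m_j\}$ is nested for small $\epsilon>0$. Divided by a suitable power of $\epsilon$, the determinant $D_\gamma(T_\epsilon)$ tends to a positive multiple of $\Delta_m(\fF_\gamma(0))$.
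\qed

\section{Invariant factors}

Regard $V=\RR^N$ as an $\RR[z]$-module on which $z$ acts as $M$, and write
\[ V=\bigoplus_{a=1}^k\RR[z]/(p_a),\qquad p_{a+1}\mid p_a,\qquad d_a=\deg p_a\ge1, \]
with $p_a$ monic and $p_{k+1}=1$. Put $q_a=p_a/p_{a+1}$. The multiplicity of $\mu$ as a root of $q_j$ is $\lambda_j(\mu)-\lambda_{j+1}(\mu)$. Thus $M$ is admissible if and only if, for all $j$, each root $\mu$ of $q_j$ with $(-1)^j\mu>0$ has even multiplicity.

\begin{lemma}\label{lemma:necessary}
If $\cQ(M)$ has a tight component $\cC$, then $M$ is admissible.
\end{lemma}

\pf
Let $\varepsilon_a$ be the generator of the $a$-th summand and compute determinants in the basis $z^i\varepsilon_a$. Put
\[ K(u_1,\ldots,u_k)=\det(u_1,\ldots,M^{d_1-1}u_1,\ \ldots,\ u_k,\ldots,M^{d_k-1}u_k). \]
Write $u_b=\sum_aF_{ab}(z)\varepsilon_a$, where $F$ is a matrix of real polynomials of degree at most $N$. Let $F_a$ be the leading principal minor of $F$ of size $a$, with $F_0=1$. We claim that, counting roots with multiplicity,
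\begin{equation}\label{eq:krylov}
K=\prod_{a=1}^k\ \prod_{q_a(\mu)=0}F_a(\mu).
\end{equation}
By density we may assume that all $F_a$ are prime to $p_1$. Over $\RR[z]/(p_1)$ we then have $F=\Lambda\Upsilon$, where $\Upsilon$ is unipotent upper triangular and $\Lambda$ is lower triangular with diagonal entries $F_a/F_{a-1}$. The columns of $\Upsilon$ give $K=1$. Since $p_a\mid p_b$ for $a\ge b$, the matrix $\Lambda$ defines a module endomorphism of $V$. Its real determinant is $\prod_a\prod_{p_a(\mu)=0}F_a(\mu)/F_{a-1}(\mu)$, which proves \eqref{eq:krylov}.

For $t_1<\cdots<t_k<t_1+1$, the strings of length $d_b$ starting at $t_b$ form a nested set, and the order of its points does not depend on the $t_b$. By Proposition \ref{prop:nested}, $K$ does not change sign on the set $\Omega$ of all the tuples $(\gamma(t_1),\ldots,\gamma(t_k))$ with $\gamma\in\cC$. This set is open in $V^k$.

Let $\mu$ be a root of $q_j$ with $(-1)^j\mu>0$. For $a\le j$, evaluation of the $a$-th component at $\mu$ is a linear form $\xi_a$ with $\xi_aM=\mu\xi_a$. For $\gamma\in\cC$, the function $w(t_1,\ldots,t_j)=\det(\xi_a(\gamma(t_b)))$ satisfies
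\[ w(t_2,\ldots,t_j,t_1+1)=(-1)^{j-1}\mu\,w(t_1,\ldots,t_j). \]
The factor is negative, so $w$ has a zero in the connected set $t_1<\cdots<t_j<t_1+1$. In other words, $F_j(\mu)$ vanishes somewhere in $\Omega$.

The set $H$ of matrices $F$ with $F_j(\mu)=0$ is the image of a real vector space under a polynomial map, since a singular matrix of size $j$ factors through $\RR^{j-1}$. No $F_a(\mu')$ with $(a,\mu')\ne(j,\mu)$ vanishes identically on $H$. To see this, use the identity matrix with its $j$-th entry replaced by $z-\mu$ or, if $\mu'=\mu$ and $a>j$, the matrix of the transposition $(j,j+1)$. Hence there is $F\in H$, representing a point of $\Omega$, for which $F_{j-1}(\mu)$ and all factors in \eqref{eq:krylov} other than $F_j(\mu)$ are nonzero. Adding small constants to the entry $F_{jj}$ gives $F_j(\mu)$ either sign. Its exponent in \eqref{eq:krylov} must therefore be even.
\qed

For the rest of this section assume $d_k\ge2$. We define recursively a set $\cM(d_1,\ldots,d_k)$ of unimodal sequences, of sum $N$ and length at most $d_1$. It is empty for $k=0$. Otherwise its elements are of two kinds:
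\begin{enumerate}[(i)]
\item the sequences $(i,j,1,\ldots,1)$ with sum $N$, with $i,j\ge1$ and with length between $2$ and $d_1$;
\item the elements of $\cM(d_2,\ldots,d_k)$, padded with zeros to length $d_1$ and then increased by $1$ in every position.
\end{enumerate}
Determinants of the first kind also occur in the cluster structures of \cite{GSV}. Call a flag $x$ {\sl generic} if $\Delta_m(x)\ne0$ for all $m$ in this set. The sequences of length $2$ show that $x$ is then transversal to $Mx$.

\begin{lemma}\label{lemma:cell}
Generic flags exist. Let $x$ and $x'$ be generic flags at which $\Delta_m$ has the same sign, for each $m\in\cM(d_1,\ldots,d_k)$. Then for some $h\in Z(M)$ there is a path of generic flags from $hx$ to $x'$.
\end{lemma}

\pf
We use induction on $k$, the case $k=0$ being trivial. Write $d=d_1$. For a flag with basis $(u_i)$ put $v=u_1$ and let $V_s$ be the span of $v,\ldots,M^{s-1}v$. For $1\le s<d$, $r=N-s-1$ and $0\le j\le r$, put
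\[ g_{s,j}=\det(v,\ldots,M^sv,\ u_2,\ldots,u_{r-j+1},\ Mu_2,\ldots,Mu_{j+1}), \]
and put $g_{0,0}=\det(u_1,\ldots,u_N)$. Up to fixed signs, the quotients $g_{s,j}/g_{0,0}$ with $s\ge1$ are the determinants of kind (i). For $1\le s\le d$, the condition $g_{s-1,0}\ne0$ says that $\dim V_s=s$ and that $u_2,\ldots,u_{N-s+1}$ define a flag $x(s)$ of $V/V_s$. The flag $x$ is determined by $v$ and $x(1)$.

If $\dim V_d=d$, then $V_d\cong\RR[z]/(p_1)$ is a direct summand of the module $V$. The induced map $\bar M$ of $V/V_d$ then has invariant factors $p_2,\ldots,p_k$. Up to fixed signs, the determinants of kind (ii) are the products of $g_{d-1,0}/g_{0,0}$ with the determinants of $x(d)$ for $\bar M$.

Fix such a vector $v$. We describe the flags $x(s)$ lying over a given $x(s+1)$. Lift a basis of $x(s+1)$ to vectors $u_2,\ldots,u_{r+1}$ of $V/V_s$. Each $x(s)$ is represented by exactly one basis
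\[ (u_2+c_2M^sv,\ \ldots,\ u_{r+1}+c_{r+1}M^sv,\ \pm M^sv),\qquad c\in\RR^r. \]
Choosing the last sign amounts to choosing the sign of $g_{s-1,0}$. The numbers $g_{s,j}$ depend only on this basis, and $g_{s,0}$ is nonzero and independent of $c$. There are two cases.

If $s=d-1$, no $g_{s,j}$ depends on $c$, because $V_d$ is invariant. They are all nonzero if $x(d)$ is generic for $\bar M$, since $x(d)$ is then transversal to $\bar Mx(d)$.

If $s<d-1$ and $j\ge1$, then $g_{s,j}$ is an affine function of $c_2,\ldots,c_{j+1}$, and the coefficient of $c_{j+1}$ is $\pm g_{s+1,j-1}$. If these coefficients are nonzero, $g_{s,1},\ldots,g_{s,r}$ are affine coordinates on $\RR^r$ and can be prescribed at will.

Starting from a generic $x(d)$ and choosing $x(d-1),\ldots,x(1)$ in turn, we obtain a generic flag.

Now take $x$ and $x'$ as in the statement. Their first vectors generate isomorphic summands with isomorphic complements. After applying an element of $Z(M)$ we may thus assume that both equal $v$. The flags $x(d)$ and $x'(d)$ are generic and have the same signs. Every element of $Z(\bar M)$ lifts to an element of $Z(M)$ fixing $v$. By induction we may therefore assume that $x(d)$ and $x'(d)$ are joined by a path of generic flags.

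It follows that $g_{d-1,0}$ has the same sign at $x$ and $x'$. By hypothesis the same is then true of $g_{0,0}$, and so of every $g_{s,j}$. Lift the path successively to $V/V_{d-1},\ldots,V/V_1$. At the first step interpolate $c$ linearly between its required end values, and at the later steps interpolate the coordinates $g_{s,j}$. All signs are preserved, and we obtain the desired path.
\qed

\begin{lemma}\label{lemma:unique}
If $d_k\ge2$, then $Z(M)$ acts transitively on the set of tight components of $\cQ(M)$.
\end{lemma}

\pf
Let $\cC$ and $\cC'$ be tight. Generic flags exist and are defined by polynomial inequations, so they are dense. Choose $\gamma\in\cC$ and $\beta\in\cC'$ with generic initial frames $x$ and $x'$. By Lemma \ref{lemma:unimodal}, all the relevant $\Delta_m$ are positive at both. By Lemma \ref{lemma:cell}, after moving $\cC$ by $Z(M)$, there is a path $x^s$ from $x$ to $x'$ with $x^s$ transversal to $Mx^s$.

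Write $(x^s,Mx^s)=h_s(x,Mx)$ with $h_0=I$. The arcs $h_s\fF_\gamma|_{[0,1]}$ extend to a path of broken curves. The last of these arcs is convex on $(0,1)$ and has the same ends as $\fF_\beta|_{[0,1]}$. Proposition \ref{prop:known}(d) and Lemma \ref{lemma:round} give $\cC=\cC'$.
\qed

\section{Products and elementary operators}

\begin{lemma}\label{lemma:product}
If $L_1$ and $L_2$ are tight, then so is $L_1L_2$. Every operator in its leaf has the form $L_1'L_2'$, with $L_i'$ in the leaf of $L_i$.
\end{lemma}

\pf
We use the classical identity of Wronskians
\begin{equation}\label{eq:wronski}
W(f_1,\ldots,f_b,h_1,\ldots,h_j)=W(f_1,\ldots,f_b)\,W(Lh_1,\ldots,Lh_j),
\end{equation}
valid when $f_1,\ldots,f_b$ is a basis of solutions of the monic operator $L$.

Let $\gamma^s$, $0\le s\le1$, be a path in $\cQ(M)$ starting at a curve of $L_1L_2$. The solutions of $L_2$ are the functions $\xi\circ\gamma^0$, where the linear form $\xi$ vanishes on a certain $M$-invariant subspace $E$. Say that $s$ {\sl splits} if $\gamma^s\bmod E$ is locally convex in $V/E$. This is an open condition and it holds at $s=0$.

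If $s$ splits, let $L_2^s$ be the operator of $\gamma^s\bmod E$. The curve $L_2^s\gamma^s$ lies in $E$, has monodromy $M|_E$, and is locally convex by \eqref{eq:wronski}. If $L_1^s$ is its operator, then $L_1^sL_2^s$ is the operator of $\gamma^s$.

Suppose that all $s<s_0$ split. For these $s$, the operator $L_i^s$ lies in the leaf of $L_i$ and is tight. Let $J$ be a compact interval of length less than $1$. There are flags of $E$ and of $V/E$ transversal over $J$ to the frames of the two curves. Together they give a flag $y^s$ of $V$ having $E$ as one of its subspaces. By \eqref{eq:wronski}, $y^s$ is transversal over $J$ to the frame of $\gamma^s$.

Let $y$ be a limit point of $y^s$ as $s\to s_0$. It still has $E$ as one of its subspaces. By Proposition \ref{prop:known}(b) it is transversal to the frame of $\gamma^{s_0}$ over the interior of $J$. Since $J$ is arbitrary, $s_0$ splits. Hence every $s$ splits, and the flags $y^s$ show that every $\gamma^s$ is convex on $(0,1)$.
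\qed

\begin{lemma}\label{lemma:elementary}
The elementary operators form a union of tight leaves. Let $k\ge1$, and let $f$ be either $z-\mu$ with $(-1)^{k-1}\mu>0$, or a monic real quadratic with no simple real roots and $f(0)\ne0$. Then there is an elementary operator whose monodromy has $k$ invariant factors, all equal to $f$.
\end{lemma}

\pf
Multiplying curves by $e^{\tau t}$ preserves frames and multiplies $M$ by $e^\tau$. We may thus assume that the eigenvalues have modulus $1$.

\smallskip
{\it Scalar monodromy.} A path in $\cQ(M)$ can be moved by $GL_N(\RR)$ so that its frames at $0$ and $1$ are fixed. The first claim then follows from Proposition \ref{prop:known}(d). For the second, use the curve
\[ \nu(t)=(\cos^{N-1}\pi t,\ \cos^{N-2}\pi t\,\sin\pi t,\ \ldots,\ \sin^{N-1}\pi t). \]
It has monodromy $(-1)^{N-1}I$ and is convex on all open intervals of length $1$.

\smallskip
{\it Doubling an arc.} From now on $N=2k$. The monodromy $R$ of $\nu(t/2)$ satisfies $R^2=-I$. Let $\Gamma$ be any smooth arc from a flag $x$ to $Rx$ which is convex on $[0,1]$. We claim that its double, formed by $\Gamma$ followed by $R\Gamma$, is convex on $(0,2)$.

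Choose a basis of $x$ with $u_i\in x_i\cap Rx_{N+1-i}$. The map $R$ reverses the order of these lines. After positive rescaling we therefore have
\begin{equation}\label{eq:R}
Ru_i=\pm u_{N+1-i}.
\end{equation}
The signs depend only on the orbit of the pair $(x,Rx)$, so they are the same for all such arcs. Hence an element of $Z(R)$ takes $x$ to $\fF_\nu(0)$. After applying it, $\Gamma$ can be deformed with fixed ends to the frame of $\nu(t/2)$. Doubling this deformation and applying Proposition \ref{prop:known}(d) proves the claim.

\smallskip
{\it Nonreal eigenvalues.} Up to conjugation the monodromy is $M_\phi=\cos\phi\,I+\sin\phi\,R$ for some $\phi=\phi_0\in(0,\pi)$. For any flag $x$, the numbers $\dim(x_i\cap M_\phi x_j)$ do not depend on $\phi\in(0,\pi)$. Indeed, for $j\le i$ and $w\in x_j$ we have $M_\phi w\in x_i$ if and only if $Rw\in x_i$; for $j>i$ use $M_\phi^{-1}$.

The curves in $\cQ(M_{\phi_0})$ which are convex on $[0,1]$ form an open set. It suffices to prove that this set is closed. Let $\Gamma_m\to\Gamma$ be the frames on $[0,1]$ of a convergent sequence of such curves, with initial flags $x^m\to x$. The limit is convex on $(0,1)$, so we need only show that $x$ is transversal to $M_{\phi_0}x$, or equivalently to $Rx$.

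For $\phi$ between $\phi_0$ and $\pi/2$ choose a path $h_\phi$ with
\[ h_{\phi_0}=I,\qquad h_\phi(x,M_{\phi_0}x)=(x,M_\phi x). \]
For large $m$, correct the ends of $h_\phi\Gamma_m$ by \eqref{eq:ends}, using orthogonal matrices. This gives arcs $\Gamma_m^\phi$ from $x^m$ to $M_\phi x^m$ which are continuous in $\phi$, with $\Gamma_m^{\phi_0}=\Gamma_m$ and $\Gamma_m^\phi\to h_\phi\Gamma$. Their ends are transversal, so by \eqref{eq:persist} they are all convex on $[0,1]$.

By the claim, the double of $\Gamma_m^{\pi/2}$ is convex on $(0,2)$. So is its limit, the double of $h_{\pi/2}\Gamma$. The values of this limit at $0$ and $1$, which are $x$ and $Rx$, are therefore transversal.

\smallskip
{\it Existence.} Take $x=\fF_\nu(0)$, with a basis as in \eqref{eq:R}. For $|c|\le1$ define $R_c$ by
\[ R_cu_i=Ru_i,\qquad R_c(Ru_i)=-u_i+2cRu_i\qquad(1\le i\le k). \]
Its invariant factors are $k$ copies of $z^2-2cz+1$. The matrix of $R^{-1}R_c$ is unipotent upper triangular, so $R_cx=Rx$. The frame of $\nu(t/2)$ on $[0,1]$ thus extends to a broken curve with monodromy $R_c$. Lemma \ref{lemma:round} gives a curve in $\cQ(R_c)$ which is convex on $[0,1]$.

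\smallskip
{\it A double root.} It remains to prove the first claim for $M=R_{\pm1}$. Let $\gamma\in\cQ(M)$ be convex on $[0,1]$ and let $\cC$ be its component. Suppose that a path joins $\gamma$ to a curve which is not convex on $(0,1)$. Applying $\Pi_{R_c}$, with $|c|<1$ and $R_c$ close to $M$, gives a path of the same kind in $\cQ(R_c)$. We have seen that this is impossible. So $\cC$ is tight.

For $j\ne k$, the function $\Delta_{(N-j,j)}$ is affine in $t$ when the basis is multiplied on the right by $\ell_i(t)$. It is nonnegative on the open set $\cU(\cC)$. If it vanished at a point of this set, it would therefore remain zero under all small moves of this kind. By Proposition \ref{prop:known}(c) it would vanish on an open set, and hence identically. This is false at $\fF_\gamma(0)$. So it has no zeros in $\cU(\cC)$.

Finally, write $M=\pm(I+Y)$, where $Y^2=0$ and $\dim\ker Y=k$. If $w\ne0$ and $Mw$ both lie in $x_k$, then $w$ or $Yw$ is a nonzero vector of $x_k\cap\ker Y$. Along a Frenet frame this happens only at isolated times. Every curve in $\cC$ thus has transversal frames at $t$ and $t+1$ for some $t$, and its operator is elementary.
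\qed

The algebra in the next lemma is a case of the induction of conjugacy classes \cite{LS}.

\begin{lemma}\label{lemma:induce}
Let $L_1$ and $L_2$ have monodromies with invariant factors $(p_a')$ and $(p_a'')$. For some $L_1'$ in the leaf of $L_1$, the monodromy of $L_1'L_2$ has invariant factors $(p_a'p_a'')$.
\end{lemma}

\pf
Let $\gamma$ be a curve of $L_1L_2$. In a basis adapted to the subspace $E$ in the proof of Lemma \ref{lemma:product}, its monodromy is
\[ M_B=\begin{pmatrix}M_1&B\\0&M_2\end{pmatrix} \]
for some $B=B_0$. For $B$ near $B_0$, the curve $\Pi_{M_B}\gamma$ agrees with $\gamma$ modulo $E$, and $L_2\Pi_{M_B}\gamma\in\cQ(M_1)$ is close to $L_2\gamma$. It therefore suffices to show that $M_B$ has the stated invariant factors for a dense set of $B$.

For an irreducible factor $f$ of the characteristic polynomial, let $\delta_i$ be the largest dimension of a submodule generated by $i$ vectors of the $f$-primary part. These numbers determine the invariant factors. A submodule of a module with $i$ generators has $i$ generators, so
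\[ \delta_i(M_B)\le\delta_i(M_1)+\delta_i(M_2). \]
The $f$-primary part is the image of a fixed polynomial in $M_B$, so equality is a Zariski open condition on $B$. Equality holds, for all $f$ and $i$, for the extension $\bigoplus_a\RR[z]/(p_a'p_a'')$.
\qed

\section{Proof of the main results}

\begin{prop}\label{prop:tight}
For every $N\ge1$, each admissible conjugacy class is the monodromy of exactly one tight leaf. This leaf consists of products of elementary operators.
\end{prop}

\pf
By Lemmas \ref{lemma:product} and \ref{lemma:elementary}, the products of elementary operators form a union of tight leaves. Let $M$ be admissible. Each $q_j$ is then a product of linear factors $z-\mu$ with $(-1)^{j-1}\mu>0$ and of quadratic factors without simple real roots. For each factor $f$ of $q_j$ take an elementary operator with $j$ invariant factors equal to $f$. Since $p_a=\prod_{j\ge a}q_j$, repeated use of Lemma \ref{lemma:induce} gives a product of elementary operators with monodromy conjugate to $M$.

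For uniqueness, let $L$ and $\hat L$ be tight, with monodromy conjugate to $M$. Choose an irreducible quadratic $f$ prime to $p_1$, and an elementary operator $S$ with $k$ invariant factors equal to $f$. The products $LS$ and $\hat LS$ are tight. Both have the invariant factors $p_1f,\ldots,p_kf$, whose degrees exceed $2$. By Lemma \ref{lemma:unique} they lie in the same leaf.

By Lemma \ref{lemma:product}, $\hat LS=L'S'$ with $L'$ in the leaf of $L$ and $S'$ in the leaf of $S$. The kernels of $S$ and $S'$ both equal the $f$-primary part of the kernel of $\hat LS$. Hence $S'=S$ and $L'=\hat L$.
\qed

\noindent{\bf Proof of Theorems \ref{theo:curves} and \ref{theo:leaves}: }
Theorem \ref{theo:curves}(a) is Lemma \ref{lemma:loose}. The statements about tight components and tight leaves follow from Lemma \ref{lemma:necessary} and Proposition \ref{prop:tight}.

A leaf is the set of operators of the curves in one component, which we may take to have positive Wronskian. The lifted monodromy is constant on that component. Two curves of positive Wronskian with the same operator differ by an element of $GL_N^+(\RR)$. So the leaf determines a conjugacy class of $\tilde G$. By Lemma \ref{lemma:loose}, every class comes from a loose leaf. Two loose operators with the same class have curves of positive Wronskian with equal lifted monodromy, and by the same lemma they lie in one leaf.
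\qed

\noindent{\bf Proof of Theorem \ref{theo:factor}: }
The first claim follows from Lemmas \ref{lemma:necessary}, \ref{lemma:product} and \ref{lemma:elementary} and Proposition \ref{prop:tight}.

For a real monic polynomial $P$, a curve of $P(\partial)$ is $t\mapsto e^{tz}\in\RR[z]/(P)$. Its monodromy is multiplication by $e^z$, and its initial flag is $(1,z,z^2,\ldots)$. The operator in the statement therefore has monodromy conjugate to $M$, provided that it is real. It is a product of the operators $P_{\mu,j}(\partial)$, where
\[ P_{\mu,j}=\prod_{a\le j}(z-\log_a\mu), \]
each taken $\lambda_j(\mu)-\lambda_{j+1}(\mu)$ times. For real $\mu$, only those with $(-1)^{j-1}\mu>0$ occur. These are the operators of the curves $|\mu|^t\nu(t)$ in $\RR^j$, and they are real and elementary. It remains to show that $P(\partial)$ is elementary for $P=P_{\mu,j}P_{\bar\mu,j}$ with $\mu$ nonreal. We may assume $\mu=e^{i\phi}$, $0<\phi<\pi$.

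The roots of $P$ are $i\theta_1,\ldots,i\theta_{2j}$, where $\theta_1<\cdots<\theta_{2j}$ are consecutive points of $\pm\phi+2\pi\ZZ$. So the signs of $\sin\theta_a$ alternate. Suppose that the frames at $0$ and $1$ are not transversal. Then there are nonzero real polynomials $f$ and $h$ with $\deg f+\deg h\le2j-2$ and $h\equiv e^zf$ modulo $P$. The real polynomial
\[ \theta\mapsto\operatorname{Im}\bigl(h(i\theta)\overline{f(i\theta)}\bigr) \]
takes the value $|f(i\theta_a)|^2\sin\theta_a$ at $\theta_a$. Its degree is at most $2j-2$, so its divided difference at these $2j$ points is zero. All the terms of that divided difference have the same weak sign. Hence $f(i\theta_a)=0$ for all $a$, which is impossible.

Thus the ends are transversal for every $\phi$. For $\phi=\pi/2$ we have the operator of $\nu(t/2)$, which is disconjugate on $[0,1]$. By \eqref{eq:persist} the same holds for all $\phi$.
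\qed

\section{Final remarks}

Divide the exponents of an operator with constant coefficients from Theorem \ref{theo:factor} by $2\pi i$. The result is a union of segments
\[ \left\{s-\tfrac{j-1}2,\ s-\tfrac{j-3}2,\ \ldots,\ s+\tfrac{j-1}2\right\}, \]
which either have imaginary center $s$ or come in pairs with centers $i\tau\pm\alpha$, $0<\alpha<\frac12$. Every such union occurs. These are exactly the parameters of the irreducible spherical unitary representations of $GL_N(\RR)$ \cite{Vogan}; see \cite{Tadic} for the $p$-adic case. Closed convex curves correspond to unitary characters, and products to parabolic induction. Elementary operators with nonreal eigenvalues correspond to Stein's complementary series, and the deformation in $\phi$ used in Lemma \ref{lemma:elementary} imitates the usual construction of that series. The remaining tight leaves involve the limit $\alpha=\frac12$. We know of no direct explanation for this agreement.

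Two questions are left open. One is whether a similar correspondence holds for the Drinfeld--Sokolov brackets of other split real groups. The other is to find the higher homotopy groups of the leaves, as was done for closed curves in $\Ss^2$ and $\Ss^3$ in \cite{S2,S3,AGS}.

\end{document}
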